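\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\SDiff}{\mathrm{SDiff}_0}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\supp}{supp}

\title{Small-time global exact controllability of the Navier-Stokes equation
to analytic states and particle configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
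\maketitle

\begin{abstract}
We study which states of a viscous incompressible fluid can be reached exactly,
without assuming that they lie on a given trajectory. On the 2D or 3D torus,
with a force supported in an arbitrary open set, we prove that there is a width
$R$, depending only on this set, such that every divergence free field which is
holomorphic in the strip of width $R$ can be reached from every initial state in
any positive time. Neither state has to be small. The final position of every
fluid particle can be prescribed exactly at the same time. With boundary
controls on a ball, we reach every field which is holomorphic near the complex
domain known to be optimal for the heat equation. The main step is to solve the
nonlinear equation backward in time outside of the control region.
\end{abstract}

% =====================================================================
\section{Introduction}
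% =====================================================================

\subsection{Description of the fluid system}

Let $d=2$ or $d=3$, let $\T^d:=(\R/2\pi\Z)^d$ and let $\omega\subset\T^d$ be any
nonempty open set. The velocity $u$ and the pressure $p$ of the fluid obey
\begin{equation}\label{eq.main}
 \left\{\begin{aligned}
  \partial_t u+(u\cdot\nabla)u-\Delta u+\nabla p&=\xi &&\text{in }(0,T)\times\T^d,\\
  \diverg u&=0 &&\text{in }(0,T)\times\T^d.
 \end{aligned}\right.
\end{equation}
A \emph{smooth controlled trajectory} is a solution $(u,p,\xi)$ of class
$C^\infty$ on $[0,T]\times\T^d$ whose force $\xi$ vanishes for $x$ outside of a
compact subset of $\omega$. The positions of the particles are given by the flow
\begin{equation}\label{eq.flow}
 \partial_tX(t,x)=u(t,X(t,x)),\qquad X(0,x)=x.
\end{equation}

We write $\D$ for the space of smooth real divergence free fields on $\T^d$,
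$\PP$ for the Leray projector (which preserves constants) and $\|\cdot\|_m$ for
the norm of $H^m(\T^d)$. We denote by $\SDiff$ the group of time-one flows of
smooth time-dependent divergence free fields. By Moser's theorem, it consists of
all volume preserving diffeomorphisms which are smoothly isotopic to the
identity. For $R>0$, we set
\begin{equation}
 |u|_R:=\sum_{k\in\Z^d}e^{R|k|}|\hat u(k)|,\qquad
 \A_R:=\{u\in\D;\ |u|_R<\infty\}.
\end{equation}
This space contains every element of $\D$ which is holomorphic near the strip
$\{|\mathrm{Im}\,z|\le R\}$.

The control region enters our results through a single number. Fix a nonzero
real function $\chi\in C_c^\infty(\omega)$. By the spectral inequality of
\cite{LR,JL}, there exist $\kappa>0$ and $C>0$ such that, for every $N\ge0$ and
every trigonometric polynomial $f$ with frequencies $|k|\le N$,
\begin{equation}\label{eq.spectral}
 \|f\|_0\le Ce^{\kappa N}\|\chi f\|_0.
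\end{equation}

\subsection{Controllability problem and main results}

The complete state of the fluid is the pair formed by the velocity and by the
configuration of the particles. We ask whether both can be brought exactly to
prescribed values, in a prescribed time. Our main result is the following.

\begin{theorem}\label{thm.main}
 Let $R:=300\kappa$. For every $T>0$, $u_0\in\D$, $u_1\in\A_R$ and
 $\Psi\in\SDiff$, there exists a smooth controlled trajectory
 of~\eqref{eq.main} such that
 \begin{equation}
  u(0,\cdot)=u_0,\qquad u(T,\cdot)=u_1,\qquad X(T,\cdot)=\Psi.
 \end{equation}
\end{theorem}

\begin{remark}
 The width $R$ depends neither on $T$ nor on the size of the data. By scaling,
 it does not depend on the viscosity either. In particular, every divergence
 free trigonometric polynomial is reachable from every control region. The
 statement about the velocity extends to divergence free $u_0\in L^2(\T^d)$: an
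 uncontrolled Leray solution is smooth on some subinterval of $(0,T/2)$, where
 the control can start.
\end{remark}

\begin{remark}
 The theorem is not a statement about uncontrolled trajectories in disguise. In
 the sense of Baire, most elements of $\A_R$ are not the final value of any
 uncontrolled smooth solution, on however short a time interval (see
 Appendix~\ref{app.generic}).
\end{remark}

No condition on $\Psi$ can be removed, since a flow always belongs to $\SDiff$.
Some analyticity of $u_1$ is also unavoidable, because smooth solutions are
analytic in space wherever the force vanishes \cite{Kahane}. In fact, analytic
fields are characterized by their reachability from finely distributed control
regions, whose total volume may be as small as one wishes.

\begin{corollary}\label{cor.analytic}
 Assume that $\bar\omega\ne\T^d$ and let $\omega_n:=\{x\in\T^d;\ nx\in\omega\}$.
 Let $T>0$ and $u_0,u_1\in\D$. Then $u_1$ is real analytic if and only if there
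 exists $n\ge1$ such that, with each translate of $\omega_n$ as control region,
 some smooth controlled trajectory joins $u_0$ to $u_1$ in time $T$.
\end{corollary}

For boundary controls on the ball $B_r:=\{x\in\R^d;\ |x|<r\}$, we obtain an
explicit complex domain, namely
\begin{equation}
 \E_r:=\{x+iy\in\C^d;\ |x|+|y|<r\}.
\end{equation}
As usual, no boundary condition is imposed and the control is the trace of the
solution.

\begin{theorem}\label{thm.ball}
 Let $T,r>0$ and let $u_0\in L^2(B_r)$ be divergence free. Let $u_1$ be a real
 divergence free field on $B_r$ which extends holomorphically to a neighborhood
 of $\overline{\E_r}$. There exists a weak solution
 $u\in C_w([0,T];L^2(B_r))\cap L^2((0,T);H^1(B_r))$ of the unforced
 Navier-Stokes equation in $(0,T)\times B_r$ with $u(0,\cdot)=u_0$ and
 $u(T,\cdot)=u_1$.
\end{theorem}

\begin{remark}
 Every solution of the heat equation in $B_r$ extends holomorphically to $\E_r$
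 at positive times \cite{SW}. This applies to the vorticity of a Stokes flow.
 Hence, already for the linearized equation, $\E_r$ cannot be replaced by a
 smaller domain of the same family. Theorem~\ref{thm.ball} says that the
 nonlinear term and the pressure cost nothing in this respect, even for large
 targets.
\end{remark}

\subsection{The set of reachable states as a motivation}

Lions asked in \cite{Lions} which states of a Navier-Stokes fluid can be
attained with localized controls. Because of parabolic smoothing, the question
has been studied in two weakened forms. Either the target is only approached, or
it is assumed to be the final value of a solution given in advance. Coron,
Marbach and Sueur, whose work \cite{CMS} is our starting point, explain in their
Section~5 that the second notion is a substitute for a description of the
reachable set. They also list the control of the particles among their
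perspectives. The two underlying questions are the following.

\medskip\noindent\textbf{Problem.} \emph{Is there an explicit class of velocity
fields, defined by regularity alone, which can all be reached exactly in small
time? Which configurations of the particles can be reached exactly?}
\medskip

Theorems~\ref{thm.main} and~\ref{thm.ball} answer the first question, and
Theorem~\ref{thm.main} answers the second, when there is no uncontrolled wall.
We stress what is not proved here. We do not address the no-slip problem of
Lions, and walls only appear in Remark~\ref{rk.walls}. Moreover, for a fixed
control region, our condition on $u_1$ is sufficient but we do not characterize
the whole reachable set.

\subsection{Known results and related previous works}

\subsubsection{Controllability to the trajectories}

Local exact controllability to the trajectories is proved in \cite{FGIP}. Global
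results rely on the return method of Coron \cite{CoronEuler,CoronNS}. They are
due to Coron and Fursikov \cite{CF} for closed surfaces, to Fursikov and
Imanuvilov \cite{FI} for the torus and for controls on the whole boundary, and
to Coron, Marbach and Sueur \cite{CMS} for walls with a Navier condition. For
no-slip walls, see \cite{CMSZ}, where a small distributed force is added. These
results reduce the reachability of a state to the existence of a trajectory
ending there. They give no criterion for this existence.

\subsubsection{Reachable states of parabolic equations}

For the heat equation on a segment, the study started in \cite{FR} and continued
in \cite{MRR,DE,HKT}, until Hartmann and Orsoni \cite{HO} identified the
reachable space as a Bergman space. Strohmaier and Waters \cite{SW} proved the
analogue of Theorem~\ref{thm.ball} for the heat equation in a ball. The
nonlinear results closest to ours are those of Laurent and Rosier \cite{LaRo},
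of Ervedoza, Le Balc'h and Tucsnak \cite{ELT} and of Ervedoza and Tendani-Soler
\cite{ETS}. They concern semilinear heat equations and small targets. We know of
no earlier result of this kind for the Navier-Stokes equation.

\subsubsection{Lagrangian controllability}

Approximate control of a patch of fluid is due to Glass and Horsin
\cite{GH1,GH2} for the Euler equation, and to Liao, Sueur and Zhang \cite{LSZ}
for the Navier-Stokes equation with Navier conditions. Nersesyan \cite{Ner}
approximately controls the flow on the torus with a force which is
finite-dimensional but not localized. In \cite{GH1,GH2,LSZ} the patch avoids the
control region, and analyticity then prevents exact results. Here, the particles
are allowed to cross $\omega$. For related results on groups of diffeomorphisms,
without a fluid equation, see \cite{AC}.

\subsubsection{Solving the equation backward}

One cannot rescale a large target into a small one, and the equation cannot be
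solved backward on the whole torus. We proceed in three steps.
\begin{enumerate}
 \item \textbf{Backward stage.} We solve the equation backward from $u_1$, but
 we switch off the viscosity of the frequency $k$ after a time of order
 $R/|k|$. Only a fixed fraction of the radius of analyticity is lost. At time
 $T-s$, the equation is violated by $O(e^{-R^2/20s})$.
 \item \textbf{Inviscid stage.} The return method brings the fluid very close to
 this approximate trajectory.
 \item \textbf{Correction stage.} Over a time $\tau$, controls for the
 linearized equation cost $e^{C\kappa^2/\tau}$ with an absolute constant $C$.
 When $R/\kappa$ is large enough, the defect can therefore be moved into
 $\omega$.
\end{enumerate}
The size of $u_1$ changes the duration of these stages and the prefactors, but
not the two exponents. This is why no smallness is needed.

Several ingredients are classical. The weighted Fourier norms go back to Foias
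and Temam \cite{FT}. The correction stage is a variant of the time iterations of
\cite{LR,LTT}, with observability deduced from analyticity as in \cite{AEWZ}.
The decomposition of a diffeomorphism into local ones is Thurston's
fragmentation argument (see \cite{Ban}). The rotation of the space variable used
for Theorem~\ref{thm.ball} was applied to the heat equation in \cite{SW}.

\subsection{Plan of the paper}

\begin{itemize}
 \item Section~\ref{sec.potential} treats flows which are irrotational outside
 of $\omega$. They give the exact control of the particles and the approximate
 control of the velocity.
 \item Section~\ref{sec.backward} constructs the approximate backward
 trajectory.
 \item Section~\ref{sec.defect} removes its defect and proves
 Theorem~\ref{thm.main} and Corollary~\ref{cor.analytic}.
 \item Section~\ref{sec.ball} proves Theorem~\ref{thm.ball}.
\end{itemize}

% =====================================================================
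\section{A special case: flows which are irrotational outside of the control region}
\label{sec.potential}
% =====================================================================

\subsection{Potential flows and flushing}

We use the convention $(\nabla v)_{ij}=\partial_jv_i$ and set
$J(v):=\nabla v-(\nabla v)^{\mathsf T}$. Thus
\begin{equation}\label{eq.J}
 (w\cdot\nabla)v=J(v)w+(\nabla v)^{\mathsf T}w.
\end{equation}
Let $g\in C_c^\infty((0,1)\times\omega;\R^d)$ and $V:=\PP g$. Since $V-g$ is a
gradient, $J(V)=J(g)$. By~\eqref{eq.J}, $V$ solves~\eqref{eq.main} with the
force
\begin{equation}\label{eq.force.V}
 \partial_tg-\Delta g+J(g)V,
\end{equation}
which is supported in $\omega$. The same holds for
$\varepsilon^{-1}V(t/\varepsilon)$, for every $\varepsilon>0$, and this
rescaling does not change the final flow.

Let $\G\subset\SDiff$ be the set of time-one flows of these fields $V$. By
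concatenation and time reversal, $\G$ is a group. Each of its elements is the
flow of a smooth controlled trajectory from rest to rest, in any prescribed
time. The next lemma is a form of the flushing property of \cite{CoronEuler}.

\begin{lemma}\label{lem.flush}
 There exist open balls $O_1,\dots,O_I$ covering $\T^d$ and
 $\Phi^1,\dots,\Phi^I\in\G$ such that $\Phi^j(\overline{O_j})\subset\omega$ for
 each $j$.
\end{lemma}

\begin{proof}
 Let $x\notin\omega$. We claim that the vectors $\PP g(x)$, for
 $g\in C_c^\infty(\omega;\R^d)$, span $\R^d$. Otherwise, there is $a\ne0$ such
 that the distribution
 $\PP(a\delta_x)=a\delta_x-\nabla\Delta^{-1}\diverg(a\delta_x)$ vanishes in
 $\omega$. It is harmonic in the connected set $\T^d\setminus\{x\}$, so it
 vanishes there. This contradicts its dipole singularity at $x$.

 Compose the flows of $d$ fields $\PP g$ whose values at $x$ form a basis. By
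 the inverse function theorem, the $\G$-orbit of $x$ is a neighborhood of $x$.
 If an orbit did not meet $\omega$, it would therefore be open. It would also be
 closed, since each point of its closure lies outside of $\omega$ and has an
 orbit which meets it. It would then be the whole torus, which is absurd. Hence
 each point is sent into $\omega$ by an element of $\G$, and we conclude by
 compactness.
\end{proof}

We fix a smooth partition of unity $(\chi_j)$ with $\supp\chi_j\subset O_j$.

\subsection{Exact control of the particles}

\begin{proposition}\label{prop.group}
 One has $\G=\SDiff$.
\end{proposition}

\begin{proof}
 Let $\mu$ be the volume form. Recall that, if $\Phi_t$ and $\Psi_t$ are the
 flows of $V_t$ and $Y_t$, then $\Phi_t^{-1}\circ\Psi_t$ is the flow of the
 pull-back $\Phi_t^*(Y_t-V_t)$.

 \textbf{Local flows.} Let $Y_t$ be divergence free and supported in a compact
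 subset of $O_j$. Its push-forward by $\Phi^j$ is divergence free and supported
 in $\omega$, so it equals its own Leray projection. After a change of time, the
 flow of this push-forward belongs to $\G$. By conjugation, so does the flow of
 $Y_t$.

 \textbf{Exact flows.} Assume that $\iota_{Y_t}\mu=\dif\alpha_t$ for a smooth
 family of $(d-2)$-forms. For $0\le j\le I$, define the divergence free field
 $Y^j_t$ by
 \[
  \iota_{Y^j_t}\mu=\dif\big((\chi_1+\dots+\chi_j)\alpha_t\big),
 \]
 so that $Y^0=0$ and $Y^I=Y$. Let $\Xi^j_t$ be the flow of $Y^j_t$ starting at a
 time $t_0$. Then $\Xi^I_t$ is the product of the maps
 $(\Xi^{j-1}_t)^{-1}\circ\Xi^j_t$. Each of them is the flow of a divergence free
 field supported in $(\Xi_t^{j-1})^{-1}(\supp\chi_j)$. This set stays in a
 compact subset of $O_j$ when $t-t_0$ is small, uniformly in $t_0$. Splitting
 $[0,1]$ into short intervals and using the first step, we find that the
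 time-one flow of $Y$ belongs to $\G$.

 \textbf{General flows.} Let $\Psi_t$ be the flow of a divergence free field
 $Y_t$, which we may assume to vanish near $t=0$ and $t=1$. Choose
 $g\in C_c^\infty((0,1)\times\omega;\R^d)$ such that $g(t)$ and $Y_t$ have the
 same mean, and let $\Phi_t$ be the flow of $V=\PP g$. The field $Y_t-V_t$ is
 divergence free with zero mean, so the form $\iota_{Y_t-V_t}\mu$ is exact, with
 a primitive which is smooth in $t$. The same is true of its pull-back by
 $\Phi_t$. Thus $\Phi_1^{-1}\circ\Psi_1\in\G$, and $\Psi_1\in\G$.
\end{proof}

\begin{remark}\label{rk.walls}
 Let $\Omega$ be a smooth bounded connected domain containing $\omega$, and let
 $\PP$ be the projector on divergence free fields tangent to $\partial\Omega$.
 Then $\PP g$ is irrotational near $\partial\Omega$, so it satisfies the slip
 condition of \cite[Section~2]{CMS}. The proof of Lemma~\ref{lem.flush} covers
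 any compact subset of $\Omega$, and the first two steps above are unchanged.
 Hence, with slip walls, the flow of any field such that
 $\iota_{Y_t}\mu=\dif\alpha_t$, with $\alpha$ compactly supported in $\Omega$,
 is realized exactly from rest to rest in any time. The control region need not
 meet the boundary.
\end{remark}

\subsection{Approximate control of the velocity}

The following statement is essentially known \cite{CF,FI}. We need it with
smooth controls and we include a proof, in the spirit of the appendix
of~\cite{CMS}.

\begin{lemma}\label{lem.approx}
 Let $u_0,u_*\in\D$. For every small $\varepsilon>0$, there exists a smooth
 controlled trajectory on $[0,\varepsilon]$, whose force vanishes near both
 endpoints, such that $u(0)=u_0$ and $\|u(\varepsilon)-u_*\|_3\le C\varepsilon$.
\end{lemma}

\begin{proof}
 Realize successively $\Phi^1,(\Phi^1)^{-1},\dots,\Phi^I,(\Phi^I)^{-1}$. This
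 gives a field $V=\PP g$ on $[0,1]$ whose flow satisfies $\Phi_1=\mathrm{id}$,
 and $\Phi_t=\Phi^j$ for $t$ in some open interval $\Lambda_j\Subset(0,1)$. Let
 $\beta_j$ be a smooth function of time going from $0$ to $1$, with $\beta_j'$
 supported in $\Lambda_j$. Set
 \[
  m_0(t,x):=u_0(x)+\sum_j\beta_j(t)\chi_j(x)\big(u_*(x)-u_0(x)\big),\qquad
  m(t,\Phi_t(x)):=(\nabla\Phi_t(x))^{-\mathsf T}m_0(t,x).
 \]
 Then $m(0)=u_0$, $m(1)=u_*$ and
 \[
  \partial_tm+(V\cdot\nabla)m+(\nabla V)^{\mathsf T}m=h,\qquad
  h(t,\Phi_t(x))=(\nabla\Phi_t(x))^{-\mathsf T}\partial_tm_0(t,x).
 \]
 The field $h$ is compactly supported in $(0,1)\times\omega$. The operator on
 the left-hand side maps gradients to gradients. By~\eqref{eq.J}, $z:=\PP m$
 therefore satisfies
 \[
  \partial_tz+\PP\big((V\cdot\nabla)z+(z\cdot\nabla)V\big)=\PP\big(h+J(g)z\big),
  \qquad z(0)=u_0,\quad z(1)=u_*.
 \]
 We take as control the sum of the force~\eqref{eq.force.V} associated with
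 $\varepsilon^{-1}V(t/\varepsilon)$ and of
 $\varepsilon^{-1}(h+J(g)z)(t/\varepsilon)$. We write the solution as
 $u(t)=(\varepsilon^{-1}V+z+y)(t/\varepsilon)$. The remainder vanishes initially
 and solves
 \[
  \partial_ty+\PP\big((V\cdot\nabla)y+(y\cdot\nabla)V\big)
  =\varepsilon\Delta(z+y)-\varepsilon\PP\big(((z+y)\cdot\nabla)(z+y)\big).
 \]
 The usual energy estimate gives
 $\frac{\dif}{\dif t}\|y\|_3\le C\|y\|_3+C\varepsilon(1+\|y\|_3)^2$. For small
 $\varepsilon$, the solution is thus smooth on $[0,1]$ and
 $\|y(1)\|_3\le C\varepsilon$.
\end{proof}

% =====================================================================
\section{Backward trajectories with an exponentially small defect}
\label{sec.backward}
% =====================================================================

\begin{proposition}\label{prop.backward}
 Let $R>0$ and $u_1\in\A_R$. There exist $s_*>0$ and a smooth real divergence
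 free field $b$ on $[-s_*,0]\times\T^d$ such that $b(0)=u_1$ and
 $|b(t)|_{R/2}\le|u_1|_R$, and whose defect
 \begin{equation}\label{eq.defect}
  F:=\partial_tb-\Delta b+\PP\diverg(b\otimes b)
 \end{equation}
 satisfies, for $0<s\le s_*$,
 \begin{equation}\label{eq.defect.size}
  \|F(-s)\|_3\le C_R\,|u_1|_R\,e^{-R^2/(20s)}.
 \end{equation}
\end{proposition}

\begin{proof}
 Let $\vartheta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1/8]$ and to
 $0$ on $[1/4,\infty)$. We look for $b(t)=U(-t)$, where
 \begin{equation}\label{eq.U}
  \partial_sU=-\vartheta(s|D|/R)\Delta U+\PP\diverg(U\otimes U),\qquad U(0)=u_1.
 \end{equation}
 Here $|D|$ is the Fourier multiplier by $|k|$.

 \textbf{The weight.} Let $\lambda:=2|u_1|_R+1$, $s_*:=R/(4\lambda)$ and
 $\Theta(x):=\int_0^x\vartheta$. For $0\le s\le s_*$ and $\varrho\ge0$, set
 \[
  \sigma(s,\varrho):=\varrho\,\big(R-R\,\Theta(s\varrho/R)-\lambda s\big).
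 \]
 The three quantities $\Theta(x)$, $x\vartheta(x)$ and $\lambda s/R$ are at most
 $1/4$. Hence $\sigma\ge R\varrho/2$ and $\partial_\varrho\sigma\ge R/4$.
 Moreover, $\sigma/\varrho$ is nonincreasing in $\varrho$, so $\sigma$ is
 subadditive in $\varrho$. It follows that
 \begin{equation}\label{eq.subadd}
  \sigma(s,|k+l|)\le\sigma(s,|k|)+\sigma(s,|l|).
 \end{equation}
 The weight is designed so that
 \begin{equation}\label{eq.dsigma}
  \partial_s\sigma(s,\varrho)=-\vartheta(s\varrho/R)\varrho^2-\lambda\varrho.
 \end{equation}

 \textbf{A priori estimate.} Consider a Fourier-Galerkin approximation
 of~\eqref{eq.U}, still denoted by $U$, and let
 \[
  Y(s):=\sum_ke^{\sigma(s,|k|)}|\hat U(s,k)|,\qquad
  Z(s):=\sum_k|k|\,e^{\sigma(s,|k|)}|\hat U(s,k)|.
 \]
 The first term of~\eqref{eq.dsigma} cancels the backward diffusion exactly.
 With~\eqref{eq.subadd}, we obtain, for almost every $s$,
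 \[
  Y'\le-\lambda Z+\sum_{k,l}|k|\,e^{\sigma(s,|k|)}|\hat U(s,l)||\hat U(s,k-l)|
  \le(2Y-\lambda)Z.
 \]
 Since $2Y(0)<\lambda$, the function $Y$ is nonincreasing. The approximations
 therefore exist on $[0,s_*]$ and satisfy $|U(s)|_{R/2}\le|u_1|_R$.
 By~\eqref{eq.U}, each of their time derivatives is bounded in each Sobolev
 space. A subsequence converges to a smooth solution of~\eqref{eq.U} with the
 same bound.

 \textbf{The defect.} We have $F(-s)=(\vartheta(s|D|/R)-1)\Delta U(s)$, which
 only contains frequencies $|k|\ge R/(8s)$. Thus
 \[
  \|F(-s)\|_3\le C|u_1|_R\sup_{|k|\ge R/(8s)}(1+|k|)^5e^{-R|k|/2}
  \le C_R|u_1|_R\sup_{|k|\ge R/(8s)}e^{-2R|k|/5},
 \]
 which is~\eqref{eq.defect.size}.
\end{proof}

% =====================================================================
\section{Removal of the defect}
\label{sec.defect}
% =====================================================================

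In this section, $R=300\kappa$, $u_1\in\A_R$ and $b$ is given by
Proposition~\ref{prop.backward}. In particular,
$|b(t)|_{2\kappa}\le B:=|u_1|_R$. The constants $C$, $C_j$ may depend on $b$ and
$\chi$. What matters is that the constants in the exponentials do not depend on
$b$.

\subsection{Cost of the control for the linearized equation}

We consider
\begin{equation}\label{eq.linear}
 \partial_tz-\Delta z+\PP\diverg(b\otimes z+z\otimes b)=\PP\xi,\qquad z(t_0)=z_0.
\end{equation}

\begin{lemma}\label{lem.linear}
 Let $[t_0,t_0+\tau]\subset[-s_*,0]$ with $0<\tau\le1$, let $0<\varepsilon<1$
 and $z_0\in\D$. There exists a smooth force $\xi$, supported in
 $(t_0,t_0+\tau)\times\supp\chi$, such that
 \begin{align}
  \|z(t_0+\tau)\|_3&\le C\tau^{-3/2}\varepsilon\|z_0\|_0,\label{eq.lin.final}\\
  \|\xi\|_{C^j}&\le C_j\tau^{-n_j}\varepsilon^{-3}e^{8\kappa^2/\tau}\|z_0\|_0
  \qquad\text{for all }j\ge0.\label{eq.lin.cost}
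 \end{align}
 The numbers $C$, $C_j$ and $n_j$ are independent of $t_0$, $\tau$,
 $\varepsilon$ and $z_0$.
\end{lemma}

\begin{proof}
 We shift time so that $t_0=0$. For a divergence free $\varphi_e\in L^2(\T^d)$,
 let $\varphi$ solve the adjoint equation
 \[
  -\partial_t\varphi-\Delta\varphi
  =\PP\big((\nabla\varphi+(\nabla\varphi)^{\mathsf T})b\big),\qquad
  \varphi(\tau/2)=\varphi_e.
 \]

 \textbf{Analyticity.} Fix $t\in(0,\tau/4)$ and let
 $\ell:=\tau/2-t\in(\tau/4,\tau/2)$. For $0\le s\le\ell$, set
 $\psi(s):=e^{2\kappa s|D|/\ell}\varphi(\tau/2-s)$. Young's convolution
 inequality gives
 \[
  \frac12\frac{\dif}{\dif s}\|\psi\|_0^2+\|\nabla\psi\|_0^2
  \le\Big(\frac{2\kappa}{\ell}+2B\Big)\|\nabla\psi\|_0\|\psi\|_0
  \le\|\nabla\psi\|_0^2+\Big(\frac{\kappa}{\ell}+B\Big)^2\|\psi\|_0^2.
 \]
 This computation is justified by Galerkin approximation. Integrating, we find
 \begin{equation}\label{eq.adj.analytic}
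  \|e^{2\kappa|D|}\varphi(t)\|_0\le e^{\kappa^2/\ell+2\kappa B+B^2\ell}\|\varphi_e\|_0
  \le Ce^{4\kappa^2/\tau}\|\varphi_e\|_0.
 \end{equation}

 \textbf{Observation.} Apply~\eqref{eq.spectral} to the frequencies $|k|\le N$
 of $\varphi(t)$ and bound the other ones with~\eqref{eq.adj.analytic}. This
 yields
 \[
  \|\varphi(t)\|_0\le Ce^{\kappa N}\|\chi\varphi(t)\|_0
  +Ce^{-\kappa N}e^{4\kappa^2/\tau}\|\varphi_e\|_0.
 \]
 We choose $N$ such that $e^{\kappa N}=M:=\varepsilon^{-1}e^{4\kappa^2/\tau}$.
 Let $\eta\ge0$ be obtained by rescaling a fixed bump function, with support in
 $(0,\tau/4)$ and integral one. Since $\|\varphi(0)\|_0\le C\|\varphi(t)\|_0$,
 averaging in $t$ gives
 \begin{equation}\label{eq.obs}
  \|\varphi(0)\|_0^2\le C\,Q(\varphi_e,\varphi_e),\qquad
  Q(\varphi_e,\tilde\varphi_e):=M^2\int\eta\,
  \langle\chi\varphi,\chi\tilde\varphi\rangle\,\dif t
  +\varepsilon^2\langle\varphi_e,\tilde\varphi_e\rangle.
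 \end{equation}

 \textbf{Duality.} By the Riesz theorem, there exists $\varphi_e$ such that
 $Q(\varphi_e,\tilde\varphi_e)=-\langle z_0,\tilde\varphi(0)\rangle$ for all
 $\tilde\varphi_e$. By~\eqref{eq.obs}, $Q(\varphi_e,\varphi_e)\le C\|z_0\|_0^2$,
 whence $\|\varphi_e\|_0\le C\varepsilon^{-1}\|z_0\|_0$. We set
 $\xi:=M^2\eta\chi^2\varphi$. Then
 \[
  \langle z(\tau/2),\tilde\varphi_e\rangle
  =\langle z_0,\tilde\varphi(0)\rangle+\int\langle\xi,\tilde\varphi\rangle\,\dif t
  =-\varepsilon^2\langle\varphi_e,\tilde\varphi_e\rangle,
 \]
 so that $\|z(\tau/2)\|_0\le C\varepsilon\|z_0\|_0$. Parabolic smoothing on
 $[\tau/2,\tau]$ gives~\eqref{eq.lin.final}. On the support of $\eta$, it also
 bounds each derivative of $\varphi$ by a negative power of $\tau$ times
 $C_j\|\varphi_e\|_0$, since $b$ is smooth on $[-s_*,0]\times\T^d$. This
 gives~\eqref{eq.lin.cost}.
\end{proof}

\subsection{Nonlinear iteration}

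\begin{proposition}\label{prop.local}
 Let $K:=1680\kappa^2$ and let $s_0>0$ be small enough. For every $v\in\D$ with
 \[
  \|v-b(-s_0)\|_3\le e^{-K/s_0},
 \]
 there exists a smooth controlled trajectory on $[-s_0,0]$ joining $v$ to $u_1$.
 Its force vanishes near $t=-s_0$, and vanishes to infinite order at $t=0$.
\end{proposition}

\begin{proof}
 For $n\ge0$, we set
 \[
  s_n:=\Big(\frac{20}{21}\Big)^ns_0,\qquad
  \tau_n:=s_n-s_{n+1}=\frac{s_n}{21},\qquad E_n:=e^{-K/s_n}.
 \]
 Then $E_{n+1}=E_n^{21/20}$ and $e^{8\kappa^2/\tau_n}=E_n^{-1/10}$. Since
 $R^2/20=4500\kappa^2\ge2K$, estimate~\eqref{eq.defect.size} gives
 \begin{equation}\label{eq.F.n}
  \|F(t)\|_3\le CE_n^2\qquad\text{for }-s_n\le t\le-s_{n+1}.
 \end{equation}
 The field $u=b+w$ solves~\eqref{eq.main} if and only if
 \[
  \partial_tw-\Delta w+\PP\diverg(b\otimes w+w\otimes b+w\otimes w)=\PP\xi-F.
 \]

 Assume that $w$ has been constructed up to time $-s_n$, with
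 $\|w(-s_n)\|_3\le E_n$. This holds for $n=0$. On $[-s_n,-s_{n+1}]$, we use the
 force given by Lemma~\ref{lem.linear} for $z_0=w(-s_n)$ and
 $\varepsilon=E_n^{1/10}$. It satisfies
 \begin{equation}\label{eq.xi.n}
  \|\xi\|_{C^j}\le C_j\tau_n^{-n_j}E_n^{3/5}.
 \end{equation}
 The solution $z$ of~\eqref{eq.linear} then obeys
 \[
  \sup_t\|z(t)\|_3\le C\tau_n^{-n_3}E_n^{3/5},\qquad
  \|z(-s_{n+1})\|_3\le C\tau_n^{-3/2}E_n^{11/10}.
 \]
 The difference $y:=w-z$ vanishes at time $-s_n$. As $H^3(\T^d)$ is an algebra
 and the dissipation absorbs one derivative,
 \[
  \frac{\dif}{\dif t}\|y\|_3^2\le C\big(\|y\|_3^2+\|z+y\|_3^4+\|F\|_3^2\big).
 \]
 If $s_0$ is small, a continuity argument and~\eqref{eq.F.n} show that $w$
 exists on the whole interval, and that
 $\sup_t\|y(t)\|_3\le C\tau_n^{-2n_3}E_n^{6/5}$. Hence
 \[
  \|w(-s_{n+1})\|_3\le C\tau_n^{-3/2}E_n^{11/10}+C\tau_n^{-2n_3}E_n^{6/5}
  \le E_n^{21/20}=E_{n+1}.
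 \]
 The last inequality holds for all $n$ once $s_0$ is small, because
 $E_n=e^{-K/(21\tau_n)}$ decays faster than any power of $\tau_n$. This closes
 the induction.

 By~\eqref{eq.xi.n}, the force extends smoothly to $t=0$, where all its
 derivatives vanish. Moreover, $\|w(t)\|_3\to0$ as $t\to0$. Thus $u$ is bounded
 in $H^3$ and has a smooth force and a smooth initial value. It is therefore
 smooth on $[-s_0,0]\times\T^d$, and $u(0)=b(0)=u_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.main}}

Choose $s_0\le T/6$ as in Proposition~\ref{prop.local}. Then apply
Lemma~\ref{lem.approx} with $u_*=b(-s_0)$, and with $\varepsilon\le T/6$ so
small that $C\varepsilon\le e^{-K/s_0}$. The two trajectories glue smoothly,
since their forces vanish near the junction. Hence any element of $\D$ can be
driven exactly to any element of $\A_R$ in a time at most $T/3$. We use this
twice.
\begin{itemize}
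 \item On $[0,T/3]$, we drive $u_0$ to $0$ and then leave the fluid at rest. Let
 $X_1\in\SDiff$ be the flow over this interval.
 \item On $[2T/3,T]$, we leave the fluid at rest and then drive it to $u_1$,
 arriving at time $T$. Let $X_3\in\SDiff$ be the flow over this interval.
 \item Once these two pieces are fixed, we use Proposition~\ref{prop.group} on
 $[T/3,2T/3]$ to go from rest to rest with the flow
 $X_3^{-1}\circ\Psi\circ X_1^{-1}$.
\end{itemize}
The force vanishes to infinite order at each junction. The resulting trajectory
is therefore smooth, and it satisfies $u(T)=u_1$ and $X(T)=\Psi$. \qed

\subsection{Proof of Corollary~\ref{cor.analytic}}

Let $f$ be a trigonometric polynomial with frequencies $|k|\le N$. Write
\[
 f(x)=\sum_{j\in\{0,\dots,n-1\}^d}e^{ij\cdot x}f_j(nx),
\]
where the frequencies of each $f_j$ are at most $N/n+\sqrt d$. Averaging over
the translations of $(2\pi/n)\Z^d$ gives $\|f\|_0^2=\sum_j\|f_j\|_0^2$ and
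$\|\chi(n\,\cdot)f\|_0^2=\sum_j\|\chi f_j\|_0^2$. Hence~\eqref{eq.spectral}
holds for $\omega_n$, and for its translates, with $\kappa/n$ in place of
$\kappa$. A real analytic $u_1\in\D$ belongs to $\A_{300\kappa/n}$ for large
$n$, and Theorem~\ref{thm.main} applies.

Conversely, each point of $\T^d$ lies outside of the closure of some translate
of $\omega_n$. The corresponding trajectory is unforced near this point. It can
be continued slightly beyond $T$ with the same property. By the interior
analyticity theorem of \cite{Kahane}, $u_1$ is analytic near this point. \qed

% =====================================================================
\section{Boundary controls on a ball}
\label{sec.ball}
% =====================================================================

In a ball, the backward problem can be solved without any defect. For a field
$v$ which is holomorphic in space, set
\begin{equation}\label{eq.rotation}
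 U(t,x):=-i\,v(T-t,-ix).
\end{equation}
The chain rule gives
\begin{equation}\label{eq.wick}
 \big(\partial_tU-\Delta U+(U\cdot\nabla)U\big)(t,x)
 =i\big(\partial_sv-\Delta v+(v\cdot\nabla)v\big)(T-t,-ix).
\end{equation}
So the backward Navier-Stokes equation is the forward one, for a complex valued
velocity on the imaginary space. We need to solve the latter in a complex domain
which reaches back to the physical ball.

\subsection{The Stokes semigroup in a complex domain}

For $\rho>0$ and $0<L<1$, let
\[
 \mathcal O:=\{x+iy\in\C^d;\ |y|<L(\rho-|x|)\}.
\]
Let $\mathcal X$ be the space of bounded continuous functions on
$\R^d\cup\mathcal O$ which are holomorphic in $\mathcal O$, with the supremum
norm. It is a Banach algebra. Below, $\PP$ is the Leray projector of $\R^d$.

\begin{lemma}\label{lem.kernel}
 For $s>0$ and $f$ with entries in $\mathcal X$, the functions $e^{s\Delta}f$
 and $e^{s\Delta}\PP\diverg f$, defined by convolution on $\R^d$, are entire and
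 satisfy
 \[
  \|e^{s\Delta}f\|_{\mathcal X}\le C\|f\|_{\mathcal X},\qquad
  \|e^{s\Delta}\PP\diverg f\|_{\mathcal X}\le Cs^{-1/2}\|f\|_{\mathcal X}.
 \]
\end{lemma}

\begin{proof}
 Let $G_s(z):=(4\pi s)^{-d/2}e^{-z\cdot z/(4s)}$. The entries of the kernel of
 $e^{s\Delta}\PP\diverg$ are
 \[
  \delta_{jl}\,\partial_kG_s+\int_s^\infty\partial_j\partial_k\partial_lG_\sigma\,\dif\sigma.
 \]
 In the cone $|\mathrm{Im}\,z|\le L|\mathrm{Re}\,z|$, we have
 $\mathrm{Re}(z\cdot z)\ge(1-L^2)|\mathrm{Re}\,z|^2$, and so
 \begin{equation}\label{eq.gauss}
  |\nabla^mG_\sigma(z)|\le C\sigma^{-(d+m)/2}e^{-c|\mathrm{Re}\,z|^2/\sigma}.
 \end{equation}
 Let $H$ be either of the two kernels. It is entire, and~\eqref{eq.gauss} shows
 that $H*f$ is entire as well. In the cone, $|H(z)|\le H^\sharp(\mathrm{Re}\,z)$
 for a function $H^\sharp$ whose integral over $\R^d$ is at most $C$ in the
 first case and $Cs^{-1/2}$ in the second. This proves the estimates at real
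 points.

 Let now $z_0=x_0+iy_0\in\mathcal O$, and set
 \[
  h(x):=y_0\,\frac{(\rho-|x|)_+}{\rho-|x_0|}.
 \]
 This map is $L$-Lipschitz, vanishes outside of $B_\rho$ and satisfies
 $h(x_0)=y_0$. The points $x+i\theta h(x)$, for $x\in B_\rho$ and
 $0\le\theta\le1$, belong to $\mathcal O$, where the form
 $H(z_0-w)f(w)\,\dif w_1\wedge\dots\wedge\dif w_d$ is closed. By Stokes'
 formula,
 \[
  (H*f)(z_0)=\int_{\R^d}H\big(z_0-x-ih(x)\big)\,f\big(x+ih(x)\big)
  \det\big(\mathrm{Id}+i\nabla h(x)\big)\,\dif x.
 \]
 To justify this near $|x|=\rho$, one first replaces $(\rho-|x|)_+$ by
 $(\rho-\delta-|x|)_+$ and lets $\delta\to0$. The argument of $H$ lies in the
 cone. The determinant has modulus at most $2$, since $\nabla h$ has rank at
 most one. The estimates follow.
\end{proof}

\subsection{Exact backward solutions}

\begin{proposition}\label{prop.wick}
 Let $u_1$ be as in Theorem~\ref{thm.ball}. There exist $\tau>0$, $r_1>r$ and a
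 smooth real solution $U$ of the unforced Navier-Stokes equation on
 $[T-\tau,T]\times B_{r_1}$ such that $U(T)=u_1$.
\end{proposition}

\begin{proof}
 The field $u_1$ is holomorphic in $\E_{r_2}$ for some $r_2>r$. We choose
 $r<\rho<r_2$ and $r/\rho<L<1$, and we set $r_1:=L\rho$.

 \textbf{Initial data.} The set $\E_{r_2}$ is invariant under multiplication by
 $i$. So $f(z):=iu_1(iz)$ is holomorphic and divergence free there. The
 antisymmetric matrix
 \begin{equation}\label{eq.potential}
  A_{jk}(z):=\int_0^1\theta^{d-2}\big(z_kf_j(\theta z)-z_jf_k(\theta z)\big)\,\dif\theta
 \end{equation}
 satisfies $\sum_k\partial_kA_{jk}=f_j$. Let $\zeta\in C_c^\infty(B_{r_2})$ be
 real, radial and equal to $1$ near $\overline{B_\rho}$. On $\R^d$, we set
 $v_0:=\diverg(\zeta A)$. This field is smooth, compactly supported and
 divergence free. It coincides with $f$ near $\overline{B_\rho}$, so it defines
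 an element of $\mathcal X$. Since $u_1$ is real,
 $f(-x)=-\overline{f(x)}$ for real $x$, and $v_0$ has the same symmetry.

 \textbf{Forward problem.} By Lemma~\ref{lem.kernel}, the Picard iteration for
 \[
  v(s)=e^{s\Delta}v_0-\int_0^se^{(s-s')\Delta}\PP\diverg(v\otimes v)(s')\,\dif s'
 \]
 converges in $\mathcal X$, uniformly on $[0,\tau]$, if $\tau$ is small. After
 reducing $\tau$, it also converges in $H^2(\R^d)$, and higher regularity
 persists. The restriction of $v$ to $[0,\tau]\times\R^d$ is thus a smooth
 complex valued solution of the Navier-Stokes equation. By uniqueness,
 $v(s,-x)=-\overline{v(s,x)}$. By analytic continuation,
 \begin{equation}\label{eq.symmetry}
  v(s,-\bar z)=-\overline{v(s,z)}\qquad\text{for }z\in\mathcal O.
 \end{equation}

 \textbf{Smoothness in the complex domain.} Let $S\subset\mathcal O$ be compact.
 By the two-constants theorem, there exists $\gamma\in(0,1)$ such that bounded
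 holomorphic functions on $\mathcal O$ satisfy
 \[
  \sup_S|g|\le C\Big(\sup_{B_\rho}|g|\Big)^\gamma\Big(\sup_{\mathcal O}|g|\Big)^{1-\gamma}.
 \]
 The $n$-th finite difference of $v$ in $s$, with step $\delta$, is
 $O(\delta^n)$ on $B_\rho$ and $O(1)$ on $\mathcal O$. It is thus
 $O(\delta^{n\gamma})$ on $S$. As $n$ is arbitrary, $v$ is smooth in
 $s\in[0,\tau]$, uniformly on $S$. By Cauchy's estimates, it is smooth on
 $[0,\tau]\times\mathcal O$. The identities $\diverg v=0$ and
 $J(\partial_sv-\Delta v+(v\cdot\nabla)v)=0$ hold on $B_\rho$, and therefore on
 $\mathcal O$.

 \textbf{Rotation.} For $x\in B_{r_1}$, the point $z=-ix$ belongs to
 $\mathcal O$, so we may define $U$ by~\eqref{eq.rotation}. Since $-\bar z=z$,
 identity~\eqref{eq.symmetry} shows that $U$ is real. It is divergence free, and
 $U(T,x)=-if(-ix)=u_1(x)$. By~\eqref{eq.wick}, the field
 $\partial_tU-\Delta U+(U\cdot\nabla)U$ is irrotational in $B_{r_1}$, so it is a
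 gradient.
\end{proof}

Together with \cite{Kahane}, this proposition also gives a local
characterization: a divergence free germ is the final value of a smooth local
solution of the unforced equation if and only if it is real analytic.

\subsection{Proof of Theorem~\ref{thm.ball}}

We use Theorems~1 and~2 of \cite{CMS} with controls on the whole boundary of
$B_r$ (this case goes back to \cite{FI}). They state the following. On any time
interval, any divergence free initial value in $L^2(B_r)$ can be driven by a
weak solution to $0$. It can also be driven to the final value of any given
trajectory, that is, of the restriction to $B_r$ of a solution in a larger
domain, satisfying Navier conditions there, with a smooth force supported
outside of $\overline{B_r}$.

Let $U$ be given by Proposition~\ref{prop.wick}, with $\tau<T$. Cut off its
pressure and its potential~\eqref{eq.potential} between $\overline{B_r}$ and
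$\partial B_{r_1}$. We obtain a smooth divergence free field, compactly
supported in $B_{r_1}$ and equal to $U$ near $\overline{B_r}$. It solves the
Navier-Stokes equation with a smooth force supported outside of
$\overline{B_r}$. Thus $U$ is a trajectory on $[T-\tau,T]$ in the above sense.
We drive $u_0$ to $0$ on $[0,T-\tau]$, and then $0$ to $U(T)=u_1$ on
$[T-\tau,T]$. \qed

% =====================================================================
\section*{Perspectives}
% =====================================================================

\begin{itemize}
 \item The constant $300$ is certainly not optimal. For a fixed control region,
 we expect that some real analytic fields are not reachable, but we have not
 proved it for the nonlinear equation. A complete description of the reachable
 set should allow for complex singularities. For the Burgers equation, poles
 appear through the Cole-Hopf transform.
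 \item Near an uncontrolled wall, the final value of a smooth trajectory
 satisfies infinitely many nonlinear compatibility conditions, which involve the
 pressure. Finding the right class of targets for the Navier or the no-slip
 condition remains open.
 \item Sections~\ref{sec.backward} and~\ref{sec.defect} use little more than the
 fact that the nonlinearity is analytic and of lower order. They should apply to
 other parabolic systems for which approximate controllability is known.
\end{itemize}

\appendix

\section{Generic targets do not lie on uncontrolled trajectories}
\label{app.generic}

We check that, for $R>0$, the final values of smooth solutions
of~\eqref{eq.main} with $\xi=0$ form a meagre subset of the Banach space $\A_R$.
The argument uses the Dirichlet quotients of Bardos and Tartar \cite{BT}.

For an integer $M\ge1$, let $S_M$ be the set of $u_1\in\A_R$ which are the final
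value of an unforced solution on $[0,1/M]$ satisfying $\|u(t)\|_4\le M$. By
compactness, $S_M$ is closed. It suffices to show that its interior is empty.

Otherwise, there exist $u_*$ and $\delta>0$ such that $S_M$ contains both $u_*$
and $u_*+\delta e^{-R|k|}a_k\cos(k\cdot x)$ for every $k\ne0$, where $a_k$ is a
unit vector orthogonal to $k$. The difference $w$ of the two corresponding
solutions satisfies
\[
 \partial_tw+(1-\Delta)w=g,\qquad\|g\|_0\le C_M\|w\|_1,
\]
and it never vanishes, by forward uniqueness. The quotient
$q:=\|w\|_1^2/\|w\|_0^2$ obeys
\[
 q'=\frac{-2\|(1-\Delta-q)w\|_0^2+2\langle(1-\Delta-q)w,g\rangle}{\|w\|_0^2}
 \le\frac{\|g\|_0^2}{2\|w\|_0^2}\le\frac{C_M^2}{2}\,q.
\]
As $q(1/M)=1+|k|^2$, we get $q\ge c_M|k|^2$ on $[0,1/M]$. For large $|k|$, it
follows that
\[
 \frac{\dif}{\dif t}\log\|w\|_0\le-q+C_M\sqrt q\le-\frac{c_M}{2}|k|^2.
\]
Hence $\delta e^{-R|k|}\le CMe^{-c_M|k|^2/(2M)}$, which fails for large $|k|$.

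\end{document}
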